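\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\DD{\mathbb D}
\def\CC{\mathbb C}
\def\EE{\mathbb E}
\def\ff{\mathbf f}
\def\eps{\varepsilon}
\def\la{\lessapprox}

\title{Smoothness of proper holomorphic maps up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32H40, 32H35, 32F45, 32U35.}

\keywords{Proper holomorphic map, boundary regularity, analytic disc,
Condition R, Lempert function, pluricomplex Green function.}

\begin{document}

\begin{abstract} A proper holomorphic map between smoothly bounded
pseudoconvex domains in $\CC^n$ is shown to be smooth up to the boundary
unless it collapses an analytic disc of the boundary to a point. In
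particular, it is smooth if the boundary of the source contains no
analytic disc, or if the target satisfies Condition R.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $\DD\subset\CC$ be the unit disc. Throughout, $D$ and $D'$ are bounded
pseudoconvex domains in $\CC^n$ with $C^\infty$-smooth boundaries, and
$F:D\to D'$ is a proper holomorphic map. We write $l_D$ for the Lempert
function of $D$ and $g_D(z,\cdot)$ for its pluricomplex Green function
with pole $z$. We say that $D$ satisfies \textit{Condition R} if its
Bergman projection preserves $C^\infty(\overline D)$.

Nikolov, Pflug and Thomas \cite{NPT} showed that the Lipschitzness of
$l_D$ and $\exp g_D$ is governed by estimates which are linear in the
distance to the boundary. These functions are holomorphic invariants, but
the distance to the boundary is not. This leads to the problem which
motivates much of their regularity theory (cf. \cite{Lem}): is $F$ smooth
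up to the boundary?

For biholomorphisms of strongly pseudoconvex domains this is Fefferman's
theorem \cite{Fef}. Bell and Ligocka \cite{BL} and Bell \cite{Bel1}
replaced strong pseudoconvexity by Condition R. For proper maps, Bell and
Catlin \cite{BC} and Diederich and Forn\ae ss \cite{DF2} proved smoothness
when the \textit{source} satisfies Condition R (see also the survey
\cite{Bed}). This condition holds for domains with Catlin's Property (P),
including those of finite type \cite{Cat}, and for domains with a
plurisubharmonic defining function \cite{BS1}. It fails on the worm
domains \cite{Bar,Chr}.

Our main result makes no assumption on the Bergman projections. For
$q\in\partial D'$ put
$$K_q:=\{p\in\partial D:\exists z_j\in D,\ z_j\to p,\ F(z_j)\to q\}.$$
An \textit{analytic disc} in a set is a nonconstant holomorphic map of
$\DD$ into that set.

\begin{theorem}\label{main} Assume that no set $K_q$ contains an analytic
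disc. Then $F\in C^\infty(\overline D)$ and
$\dist(F(z),\partial D')\asymp\dist(z,\partial D)$.
\end{theorem}

\begin{corollary}\label{cor} The conclusion of Theorem \ref{main} holds in
each of the following cases:

{\rm(i)} $\partial D$ contains no analytic disc;

{\rm(ii)} $D'$ satisfies Condition R (for example, $D'$ is convex);

{\rm(iii)} $F$ extends continuously to $\overline D$ with totally
disconnected fibers.
\end{corollary}

\noindent{\bf Remark A.} (a) The absence of analytic discs is strictly
weaker than Property (P) \cite{Sib}. To our knowledge it is not known to
imply Condition R.

(b) In (ii) the source is arbitrary. Together with \cite{BC,DF2}, this
shows that Condition R on \textit{either} domain suffices. Bell
\cite{Bel1} proved this for biholomorphisms, where one can pass to the
inverse map.

(c) We have not been able to exclude analytic discs in $K_q$ in general.
So the problem for proper maps between two arbitrary smoothly bounded
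pseudoconvex domains is not settled here. The hypothesis is used only
once, to obtain (\ref{small}) below.
\smallskip

Theorem \ref{main} is the combination of the next two results. The first
one is the main step; even the continuity of $F$ is part of its
conclusion.

\begin{proposition}\label{hol} If no $K_q$ contains an analytic disc, then
$F$ extends to a H\"older map on $\overline D$ with finite fibers, and
$\dist(F(z),\partial D')\asymp\dist(z,\partial D)$.
\end{proposition}

\begin{proposition}\label{smo} If $F$ extends to a H\"older map on
$\overline D$ with finite fibers, then $F\in C^\infty(\overline D)$.
\end{proposition}

Returning to \cite{NPT}, we get the following invariance.

\begin{corollary}\label{lip} Assume that no $K_q$ contains an analytic
disc. Then:

{\rm(i)} $\exp g_D$ is Lipschitz on $K\times D$ for all $K\Subset D$ if
and only if the same is true for $D'$;

{\rm(ii)} if $l_{D'}$ is Lipschitz on $K'\times D'$ for all
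$K'\Subset D'$, then the same is true for $D$.
\end{corollary}

\noindent{\bf Remark B.} To prove Proposition \ref{hol}, we lift the
normal discs of $D'$ to $D$ and translate them, in the spirit of the
perturbations of discs in \cite{NPT}. The translations are corrected by
D'Angelo's form, and Lemma \ref{form} is a quantitative version of the
closedness of this form, due to Boas and Straube \cite{BS2}. Related uses
of high smoothness of the boundary for estimating discs appear in
\cite{PZ}. Proposition \ref{smo} uses Bell's integration by parts
\cite{Bel1,Bel2} and a vector-valued version of Kohn's weight
$e^{t|w|^2}$ \cite{Koh}. Weighted or modified projections were proposed as
substitutes for Condition R in \cite{Kra,McN}.

We also need the \textit{division theorem} of \cite{BC,DF2}. Let $\Omega$
be a smoothly bounded pseudoconvex domain, let
$u\in\mathcal O(\Omega)\cap C^\infty(\overline\Omega)$ vanish to at most
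finite order at $p\in\partial\Omega$, and let $h\in\mathcal O(\Omega)$ be
bounded. If $uh^N\in C^\infty(\overline\Omega)$ for all $N\in\mathbb N$,
then $h$ is smooth up to the boundary near $p$.

\section{Proofs}

{\it Notation.} Let $r\in C^\infty(\CC^n)$ be positive exactly on $D$ and
equal to the signed distance near $\partial D$. For $Z\in\CC^n$ put
$Z\varphi=\sum Z_j\partial\varphi/\partial z_j$. Let $\nu$ be the inner
unit normal to the level sets of $r$. Then $\nu r=1/2$ and
$$r(z+Z)=r(z)+2\Re Zr+O(|Z|^2).$$
Primes refer to $D'$. For $x\in D$ we write $r'(x)$ for $r'(F(x))$, and we
set $L=\log(1/r)$, $L'=\log(1/r')$.

Let $k$ be the degree of $F$, let $G_1,\dots,G_k$ be its local inverses,
and put $J=\det F'$. The function $\mathcal J=\prod_jJ\circ G_j$ is
holomorphic on $D'$, and its zeros are the critical values of $F$.

By \cite{DF1} there is a function $\phi$, comparable to a positive power
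of $r$, such that $-\phi\in PSH(D)$. The Hopf lemma, applied to
$-\phi'\circ F$ and to $-\min_j\phi\circ G_j$, gives
\begin{equation}\label{hopf}
L/A\le L'\le AL\quad\mbox{near }\partial D.
\end{equation}

The coordinates of the $G_j$ are roots of monic polynomials of degree $k$
with bounded holomorphic coefficients. So, if $g\in\mathcal O(\DD,D')$,
the continuous lifts of $g$ are $1/k$-H\"older on compact subsets of
$\DD$, uniformly in $g$. Hence for every $N\ge1$ there is an $N'$ with
\begin{equation}\label{open}
F(\mathbb B(x,r^N/2))\supset\mathbb B(F(x),r^{N'}).
\end{equation}
Since $\int_{D'}\sum|\det G_j'|^2<\infty$, there is an $N_0$ such that
every ball $\mathbb B(x,r^{10})$ contains a point where
$|\mathcal J\circ F|\ge r^{N_0}$. We call such points \textit{generic}.
Moving $x$ by $r^{10}$ will never affect our estimates.

All estimates are made at a point $x$ near $\partial D$. We write
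$a\la b$ if $a\le C_\eps r^{-\eps}b$ for every $\eps>0$. A quantity is
\textit{negligible} if it is $O(r^c)$ for some $c>0$, and $a\equiv b$
means that $a-b$ is negligible. A function is \textit{almost holomorphic}
if its $\bar\partial$ is negligible. It is \textit{almost
plurisuperharmonic} if its Levi form is bounded above by a negligible
quantity.

We constantly use the Landau--Kolmogorov inequality
\begin{equation}\label{LK}
\|\nabla^j\varphi\|_\infty\le
C\|\varphi\|_\infty^{1-j/m}\|\varphi\|_{C^m}^{j/m},\qquad j<m,
\end{equation}
on intervals and polydiscs, with arbitrarily large $m$. It shows that if
all derivatives of a negligible function are $\la1$, then they are
negligible. A \textit{(poly)disc through $x$} is a holomorphic map
$f:\DD^m\to D$ with $f(0)=x$.

\begin{lemma}\label{har} {\rm(i)} Let $f$ be a polydisc through $x$ and
$2\le R\le1/r$. Then $(RL)^{-C}\le r\circ f/r(x)\le(RL)^C$ on
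$(1-1/R)\DD^m$. All derivatives of $r\circ f$ on $\frac12\DD^m$ are
$\la r(x)$. The same holds in $D'$.

{\rm(ii)} Let $x$ be generic, $g\in\mathcal O(\DD,D')$ and $g(0)=F(x)$.
Then $L^{-C}\le r/r(x)\le L^C$ on the component of
$\{(\zeta,z):|\zeta|<1/2,\ F(z)=g(\zeta)\}$ containing $(0,x)$.
\end{lemma}

{\it Proof.} Let $v>0$ be superharmonic on $\DD$, with $v\ge a$ on a disc
of small hyperbolic radius $\delta$. Comparison with the Green function
gives $v\ge cae^{-Cd}/\log(1/\delta)$ at hyperbolic distance $d$ from that
disc.

For (i) we may assume $m=1$. Take $v=\phi\circ f$. Of two given points,
take as center the one where $r\circ f$ has the larger value $r_1$, and
let $\delta=cr_1$. This gives the first claim. The second follows from
(\ref{LK}), since the $C^m$-norms of $r\circ f$ are bounded.

For (ii) apply the same argument, with $\delta=cr_1^k$, to
$$v_p=\min_{\#B=p}\ \sum_{j\in B}\phi\circ G_j\circ g,\qquad1\le p\le k.$$
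It shows that the $p$-th smallest of the numbers $r(G_j(g(\zeta)))$ varies
by at most a factor $L^C$. So the values of $r$ lie in $k$ intervals of
ratio $L^C$, and connectedness gives the claim.\qed
\smallskip

The following observation will also be used often. If $|Y|\le r^{1-\eps}$
and $|Yr|\le r^{1+c}$, with $\eps<1/4$, then $x+\tau Y\in D$ for
$|\tau|<r^{-c'}$. Hence
\begin{equation}\label{tan}
Y\varphi\equiv0\quad\mbox{if the derivatives of $\varphi$ along discs are
$\la1$.}
\end{equation}

Let $\theta$ be the real $1$-form, smooth up to the boundary, with
$\theta(\bar X)=2\sum\nu_jr_{j\bar k}\bar X_k$. Where $Zr\ne0$, put
$\theta_Z=2\Re\bar\partial\log Zr$.

\begin{lemma}\label{form} Let $f$ be a polydisc through $x$. On
$\frac12\DD^m$ there is a real function $\Theta$ with $\Theta(0)=0$ and
$d\Theta\equiv f^*\theta$. Moreover:

{\rm(i)} $e^{-\Theta}(Zr)\circ f$ is almost holomorphic for every unit
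vector $Z$;

{\rm(ii)} where $|Zr|\ge c$, the forms $f^*(\theta-\theta_Z)$ and
$f^*\partial\bar\partial\arg Zr$ are negligible;

{\rm(iii)} $u=e^{-\Theta}r\circ f/r(x)$ is almost plurisuperharmonic.
\end{lemma}

{\it Proof.} It suffices to estimate at the center of a disc. Let
$X=f'(0)$. By Lemma \ref{har}, $|X|\le C$, while $|Xr|$ and
$|X\bar Xr|$ are $\la r$.

By pseudoconvexity, the form $Cr|Y|^2-\sum r_{j\bar k}Y_j\bar Y_k$ is
semipositive on $\{Yr=0\}$. It is $\la r$ at $X-2(Xr)\nu$. The
Cauchy--Schwarz inequality gives $|\bar X(Yr)|\la r^{1/2}$ for unit $Y$
with $Yr=0$. Writing $Z=Y+2(Zr)\nu$, we get
\begin{equation}\label{con}
|\bar X(Zr)-\theta(\bar X)Zr|\la r^{1/2}.
\end{equation}
In particular $f^*(\theta-\theta_Z)$ is negligible.

Choose a complex affine function $b$ such that
$\gamma(\tau)=b(\tau)Zr(x+\tau X)$ satisfies $\gamma(0)=1$ and
$\Im\gamma=O(|\tau|^2)$. For $\xi=\pm c\sqrt r$ put
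$$\rho(\tau)=r(x+\tau X+i\xi b(\tau)Z)=r(x+\tau X)-2\xi\Im\gamma+O(r),$$
where the error is estimated in $C^2$. Since $-\log r$ is
plurisubharmonic near $\partial D$, we have
$\rho_{\tau\bar\tau}\le|\rho_\tau|^2/\rho\la r$ at $0$. Using both signs
of $\xi$, we get $|(\Im\gamma)_{\tau\bar\tau}(0)|\la r^{1/2}$. But
$(\Im\gamma)_{\tau\bar\tau}(0)=X\bar X\arg Zr$. This proves (ii).

Now $d\theta_Z$ is a constant multiple of $\partial\bar\partial\arg Zr$.
So $f^*\theta$ is closed up to a negligible error, and radial integration
gives $\Theta$. Then (i) follows from (\ref{con}).

For (iii) let $Z=\nu(x)$. By (i) there is a holomorphic polynomial $b$
such that the $2$-jet at $0$ of $2be^{-\Theta}(Zr)\circ f-1$ is
negligible. Put
$$s(\tau)=-1-2u_\tau(0)\tau,\qquad f_1=f+r(x)sbZ.$$
Up to $O(r^{1+c})$, the $2$-jet of $r\circ f_1$ is that of
$r(x)e^\Theta(u+\Re s)$, and $u+\Re s$ vanishes to first order at $0$. So
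$f_1$ touches $\partial D$ at $0$ up to $O(r^{1+c})$. The Levi condition
gives $(r\circ f_1)_{\tau\bar\tau}(0)\le Cr^{1+c}$, that is,
$u_{\tau\bar\tau}(0)\le Cr^c$.\qed
\smallskip

If the segment $[x,x+Y]$ lies in $D$, put
$$H(x,Y)=r'(x+Y)\exp\Big(-\int_{[x,x+Y]}F^*\theta'\Big),\qquad
h_x(s)=\frac{H(x,sr\nu)}{r'(x)}.$$
We consider $h_x$ on
$$\Omega_R=\{s=s_1+is_2:|s|\le R,\ 1+s_1\ge1/R\}$$
and write $\partial_1,\partial_2$ for the derivatives in $s_1,s_2$. The
\textit{normal disc} at $F(x)$ is $\zeta\mapsto F(x)+\zeta r'\nu'$.

\begin{lemma}\label{prof} Let $R=r^{-\eps}$ with $\eps>0$ small enough,
and let $Z$ be a unit vector with $|2Zr(x)-1|\le1/2$.

{\rm(i)} On $\Omega_R$, the function $h_x$ is positive and almost
superharmonic, and its derivatives are $\la R^C$. If $y=x+sr\nu$,
$s\in\Omega_R$, then $L'(y)-L'(x)=O(\log R)$ and
$$h_y(s')\equiv h_x(s+(1+s_1)s')/h_x(s),\qquad|s'|\le1/2.$$

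{\rm(ii)} $H(x,vZ)/r'\equiv h_x(2vZr/r)$ if $2vZr/r\in\Omega_R$.

{\rm(iii)} Let $f$ be a disc through $x$ which $F$ maps into the half of
radius $1/2$ of a normal disc. Then $H(f(\tau),vZ)/r'(x)$ is almost
plurisuperharmonic in $(\tau,v/r)$ at $\tau=0$ and the points $v$ from
{\rm(ii)}. For $j=1,2$, the function
$(r^j/r')(x)\,\partial_v^jH(f(\tau),vZ)|_{v=0}$ is almost holomorphic.
\end{lemma}

{\it Proof.} Let $f$ be any disc through $x$. The map
$(\tau,v)\mapsto f(\tau)+vZ$ takes values in $D$ if $2vZr/r\in\Omega_{2R}$
and $|\tau|<R^{-C}$. Compose it with $F$, call the result $w(\tau,v)$, and
apply Lemmas \ref{har} and \ref{form} in $D'$. The losses are powers of
$R$, so negligible terms remain negligible if $\eps$ is small.

We get an approximate primitive $\Theta'$ of $w^*\theta'$. It is
$O(\log R)$, since $|\theta'|\le C|dw|$ and $\Omega_R$ has hyperbolic
diameter $O(\log R)$ in $\Omega_{2R}$. With $u'=e^{-\Theta'}r'/r'(x)$ we
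have
$$H(f(\tau),vZ)/r'(x)\equiv e^{\Theta'(\tau,0)}u'(\tau,v).$$
This and (\ref{tan}) give (i) and (ii).

In (iii), $\partial_\tau w(\tau,0)=a(\tau)W$ with a fixed unit vector $W$
and $|a|\la r'$. So $\Theta'(\tau,0)\equiv0$, and the first claim follows.
Next,
$$\partial_{\bar\tau}u'\equiv
\frac{e^{-\Theta'}}{r'(x)}(\bar\partial r'-r'\theta')
(\overline{\partial_\tau w}).$$
The vector $\overline{\partial_\tau w}$ is antiholomorphic in $v$. So it
may be replaced by $\overline{aW}$ when we apply $\partial_v^j$ at $v=0$.
The term with $\theta'$ is then negligible. The other term is a multiple,
of size $\la1$, of the conjugate of $e^{-\Theta'}Wr'$, and
$e^{-\Theta'}Wr'$ is almost holomorphic. This gives the second claim.\qed
\smallskip

The lift of a disc may have many branch points. To deal with them we
average over Brownian paths. Let $\zeta_t$ be planar Brownian motion,
started at $0$ and stopped at the first time $T$ when $|\zeta_t|=1/4$.

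\begin{lemma}\label{bm} Let $x$ and $g$ be as in Lemma
{\rm\ref{har}(ii)}, and let $x_t$ be the lift of $g(\zeta_t)$ starting at
$x$. Call a disc $f$ \textit{admissible} if it lies in the component
considered there.

{\rm(i)} If $\varphi$ is bounded and smooth, and $\varphi\circ f$ is
almost superharmonic for all admissible $f$, then
$\EE\varphi(x_T)\le\varphi(x)+O(r^c)$.

{\rm(ii)} If a $1$-form and its derivatives are negligible on admissible
discs, then its Stratonovich integral along $x_t$ is negligible in $L^1$.

The same holds if $T$ is replaced by an earlier stopping time.
\end{lemma}

{\it Proof.} Let $B$ be the zero set of $\mathcal J\circ g$, and let
$\varrho$ be the Poincar\'e density of $\frac12\DD\setminus B$, normalized
by $\Delta\log\varrho=4\varrho^2$. The universal covering of this domain
lifts to admissible discs. So in It\^o's formula the errors in the drift
and in the quadratic variation are $O(r^c\varrho^2)$. It remains to show
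that
\begin{equation}\label{time}
\EE\int_0^T\varrho(\zeta_t)^2dt\le CL.
\end{equation}

On $\frac14\overline\DD$ we have
$\varrho\le1/\min\{1/4,\dist(\zeta,B)\}$ and
$|\mathcal J\circ g|\le r^{-C}\min\{1,\dist(\zeta,B)\}$. Hence
$\log(\varrho|\mathcal J\circ g|)\le CL$ there. At $0$ this function is at
least $-CL$, because $x$ is generic. Off $B$ its Laplacian is
$4\varrho^2$, and $\zeta_t$ almost surely avoids $B$. It\^o's formula
gives (\ref{time}).\qed
\smallskip

{\it Proof of Proposition \ref{hol}.} Let first $g$ be the normal disc at
$F(x)$, with $x$ generic. We claim that
\begin{equation}\label{small}
\sup_t|x_t-x|\to0\quad\mbox{uniformly as }x\to\partial D.
\end{equation}
Indeed, let $F(x)\to q$. Along a subsequence, the $k$-sheeted curves
$\{(\zeta,z):F(z)=g(\zeta)\}$ converge to an analytic curve in
$\DD\times K_q$. Since $K_q$ contains no analytic disc, this curve is the
product of $\DD$ and a finite set. This gives (\ref{small}).

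Put $Z=\nu(x)$ and
$$y_t=1+\Re\zeta_t\equiv r'(x_t)/r'(x),\qquad
\Theta_t=\int_0^t\theta_Z(\circ\,dx_t).$$
The process $x_t$ is a martingale of oscillation $o(1)$. By the
John--Nirenberg--Garsia inequality, its quadratic variation $V$ satisfies
$\EE e^{NV}\to1$ for every $N$. The drift and the quadratic variation of
$\Theta_t$ are bounded by $CV$. Hence
\begin{equation}\label{mom}
\EE\exp\big(N\sup_t|\Theta_t|\big)\to1\quad\mbox{for every }N.
\end{equation}

The aim of Steps 1--4 is to prove that
$$e(x):=\sup_{|s|\le1/2}|h_x(s)-1-s_1|$$
is negligible. Call a sequence tending to $\partial D$ \textit{singular}
if $e\ge r^{o(1)}$ along it. Suppose that singular sequences exist, and
let $\mu\in[1/A,A]$ be the supremum of $\limsup L/L'$ over all of them. By
diagonal arguments, some singular sequence satisfies $L/L'\to\mu$, and for
each $\eta>0$ the function $e$ is negligible on $\{L/L'\ge\mu+\eta\}$.
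\smallskip

\textit{Step 1.} If $e$ is negligible on a disc $f$, then on a smaller
disc
\begin{equation}\label{reg}
f^*(d\log r-\theta)\equiv f^*(d\log r'-F^*\theta').
\end{equation}

Indeed, consider $u'$ on the bidisc $f(\tau)+vZ$, $Z=\nu(f(0))$, with $v$
measured in units of $r$. It is almost plurisuperharmonic, and
$u'_{v\bar v}\equiv0$ at $v=0$. By the Cauchy--Schwarz inequality,
$u'_{v\bar\tau}\equiv0$ there. By Lemma \ref{prof}(ii),
$$u'_v(\tau,0)\equiv(u'/u)\,e^{-\Theta}Zr.$$
So the positive function $u'/u$ is almost holomorphic, by Lemma
\ref{form}(i). Its differential is therefore negligible, which is
(\ref{reg}).

In particular, for a normal disc at a generic point with
$L/L'\ge\mu+\eta$, Lemma \ref{bm}(ii) gives
\begin{equation}\label{grow}
\log\big(r(x_T)/r(x)\big)\equiv\log y_T+\Theta_T
\end{equation}
outside an event of negligible probability.
\smallskip

\textit{Step 2.} There is an $\eta_1>0$ such that, on
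$\{L/L'\ge\mu-\eta_1\}$,
\begin{equation}\label{mon}
\partial_2h_x(0)\equiv0,\qquad\partial_1h_x(0)\ge-O(r^c).
\end{equation}

Fix $\vartheta>0$ so small that Lemma \ref{prof} holds with
$R=r^{-2\vartheta}$. Choose $\eta_0>0$ and $\mu_1$ with
$(1-\vartheta)(\mu+2\eta_0)<\mu_1<\mu$. For a small fixed $\alpha>0$ and
for $\eps>0$ put
$$\mathcal W=r'^{\,-\alpha\mu_1}+r^{-\alpha(1-\vartheta)}
+\eps r'^{\,-1/2},\qquad
m=\sup\frac{1-h_x(s)}{(|s|r)^\alpha\,\mathcal W(x)}.$$
The supremum is taken over $x$ in a fixed collar of $\partial D$ and over
$s_1\ge0$, $0<|s|\le r^{-\vartheta}$. We have $1-h_x(s)\le1$ and
$1-h_x(s)\la|s|$. So $m<\infty$ if $\alpha A<1/2$.

We show that $m$ stays bounded as $\eps\to0$. Otherwise $m\to\infty$ along
a sequence, and the supremum is attained, up to a factor $1+o(1)$, at
pairs $(x,s)$ with $x$ generic and $x\to\partial D$. For such pairs
$|s|^\alpha r^{\alpha\vartheta}\le1-h_x(s)\la|s|$. Hence $|s|\ge r$ and
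\begin{equation}\label{low}
(|s|r)^\alpha\,\mathcal W(x)\ge r^{2\alpha}.
\end{equation}

Translate the lift of the normal disc by $v_tZ$, where
$$v_t=\frac{sr(x)e^{\Theta_t}}{2Zr(x_t)},\qquad
s_t:=\frac{2v_tZr(x_t)}{r(x_t)}=se^{\Theta_t}\frac{r(x)}{r(x_t)}.$$
Then $\Re s_t\ge0$. We stop the process if $|s_t|$ reaches
$r^{-3\vartheta/2}$. By (\ref{mom}) and Lemma \ref{har}(ii), this has
negligible probability.

The Stratonovich differential of $\log v_t$ is the bounded $(1,0)$-form
$-2i\partial\arg Zr$. By Lemma \ref{form}(ii), $(x_t,\log v_t)$ is
therefore a conformal local martingale, up to a drift $O(r^c\varrho^2)$.
By Lemma \ref{prof}(iii) and (\ref{time}), $H(x_t,v_tZ)/r'(x)$ is a
supermartingale up to a negligible error. Also $y_t$ is a martingale. So
Lemma \ref{prof}(ii) gives
\begin{align}
1-h_x(s)&\le\EE\big[y_T(1-h_{x_T}(s_T))\big]+O(r^c)\notag\\
&\le m(|s|r)^\alpha\,
\EE\big[y_Te^{\alpha\Theta_T}\mathcal W(x_T)\big]+O(r^c).\label{doob}
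\end{align}
The second line is also valid where $|s_T|>r(x_T)^{-\vartheta}$, since
there $(|s_T|r(x_T))^\alpha\mathcal W(x_T)\ge1$. The exponent $c$ does not
depend on $\alpha$, and we take $2\alpha<c$.

We claim that the last expectation is at most $(1-c_1)\mathcal W(x)$, with
a fixed $c_1>0$. For the first and third terms of $\mathcal W$ this
follows from (\ref{mom}), because $\EE y_T^{1-\beta}<1$ for $0<\beta<1$.
For the second term there are two cases.

Case 1. $L/L'\le\mu+\eta_0$ at $x$. Then, along the whole lift, the second
term is a negligible multiple of the first.

Case 2. $L/L'>\mu+\eta_0$ at $x$. Then (\ref{grow}) holds, and the second
term is treated like the first, with $\beta=\alpha(1-\vartheta)$.

Now (\ref{low}) and (\ref{doob}) give $(1-o(1))m\le(1-c_1)m+o(1)$, a
contradiction. Letting $\eps\to0$, we obtain
$$1-h_x(s)\le C\big((r/r'^{\,\mu_1})^\alpha+r^{\alpha\vartheta}\big),
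\qquad s_1\ge0,\ |s|\le1.$$
The right side is negligible where $L/L'\ge(\mu+\mu_1)/2$. Since
$h_x(0)=1$ and the second derivatives of $h_x$ are $\la1$, this implies
(\ref{mon}).
\smallskip

\textit{Step 3.} There is an $\eta_2>0$ such that
$\partial_1^2h_x(0)\equiv0$ on $\{|L/L'-\mu|\le\eta_2\}$.

Put $A_j(x)=r'r^{-j}\partial_1^jh_x(0)$, $j=1,2$. We derive two properties
of these real functions on $\{L/L'\ge\mu-\eta_1/2\}$.

By (\ref{mon}) and Lemma \ref{prof}(i), $\partial_2h_x$ is negligible near
the segment $[0,1]$. Since $h_x$ is almost superharmonic, $\partial_1h_x$
is nonnegative and decreasing on this segment, up to negligible errors. So
its modulus there is at most $|\partial_1h_x(0)|+O(r^c)$. By (\ref{LK}),
\begin{equation}\label{fc}
|A_2|\la|A_1|/r+r^c\,r'/r^2.
\end{equation}

Next, by (\ref{mon}) and Lemma \ref{prof}(ii),(iii), the functions
$(Zr)^jA_j$ are almost holomorphic along the lift of a normal disc, in
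units of $r'/r^j$. Since $A_j$ is real, the form $dA_j+jA_j\theta_Z$ is
negligible in these units. By Lemma \ref{bm}(ii) and (\ref{mom}), with
probability tending to $1$,
\begin{equation}\label{tr}
e^{j\Theta_T}A_j(x_T)=A_j(x)+O(r^c\,r'/r^j),\qquad\Theta_T=o(1).
\end{equation}
The event $y_T\ge1.1$ has a fixed positive probability. So we may choose
an outcome for which $y_T\ge1.1$, (\ref{tr}) holds, and (\ref{grow}) holds
whenever it applies. Replace $x_T$ by a nearby generic point and repeat.
Starting from $x^0=x$, we get points $x^0,x^1,\dots$, as long as
$L/L'\ge\mu-\eta_1/2$.

Let $\mu_0=\min\{\mu,1\}$ and $K=r(x)^{-\eps}$. Here $\eps$ is small
compared with $\eta_1$ and with the exponents $c$ in (\ref{fc}) and
(\ref{tr}), and $\eta_2$ is small compared with $\eps$. Stop at the first
index $N$ for which
$$r(x^N)\ge K^{\mu_0/2}r(x)\quad\mbox{or}\quad r'(x^N)\ge Kr'(x).$$
Then $N=O(\log K)$, and $L/L'\ge\mu-\eta_1/2$ up to this index. Put
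$$Q_i=L(x^i)-L(x)+\mu_0\log\big(r'(x^i)/r'(x)\big).$$
By Lemma \ref{har}(ii), $Q_{i+1}\le Q_i+C\log L$ for all $i$. If
$Q_i\ge3\eta_2L'(x)$, then $L/L'\ge\mu+2\eta_2$ at $x^i$, and (\ref{grow})
gives $Q_{i+1}\le Q_i+o(1)$. Therefore $Q_i\le4\eta_2L'(x)$ for all
$i\le N$. It follows that $r(x^i)\ge r(x)/K$ for all $i\le N$, and that
$r(x^N)\ge K^{\mu_0/2}r(x)$ in both cases.

Apply (\ref{fc}) at $x^N$ and transport it back by (\ref{tr}). The product
of the factors $e^{j\Theta_T}$ is $r^{o(1)}$, and $|A_1(x)|\la r'/r$.
Hence
$$|\partial_1^2h_x(0)|\la r(x)/r(x^N)+K^Cr^c,$$
which is negligible.
\smallskip

\textit{Step 4.} Let $x$ run through a singular sequence with
$L/L'\to\mu$. Let $R=r^{-\eps}$ with $\eps$ very small. By Lemma
\ref{prof}(i), Steps 2 and 3 apply at all points $x+sr\nu$,
$s\in\Omega_R$. Hence
$$h_x(s)\equiv1+ps_1\quad\mbox{on }\Omega_R,$$
where $p=\partial_1h_x(0)\ge-O(r^c)$. Positivity of $h_x$ gives
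$p\le1+O(r^c)$. Since the sequence is singular, $1-p\ge r^{o(1)}$.

Run a Brownian motion in the $s$-plane from $0$ until it leaves
$\Omega_R$. Its image under $s\mapsto F(x+sr\nu)$ is a bounded martingale,
so the integral of $\theta'$ along it is bounded in $L^1$. By Lemma
\ref{form}, this integral differs negligibly from the integral along the
segment. So there is an $s$ with $1+s_1=1/R$ and $|s|\le C$ for which the
integral of $F^*\theta'$ along the segment from $x$ to $y=x+sr\nu$ is
bounded.

We have $h_x(s)\ge r^{o(1)}$. Thus $L'(y)\le L'(x)+o(L)$, while
$L(y)=(1+\eps)L(x)+O(1)$. Moreover, $h_y\equiv1$ by Lemma \ref{prof}(i).
So the points $y$ form a singular sequence with
$\liminf L/L'\ge(1+\eps)\mu$. This contradicts the definition of $\mu$.

We conclude that $e$ is negligible, and that (\ref{reg}) holds on all
discs.
\smallskip

\textit{Step 5.} Let $\Phi:D'\to\CC^N$ be the bounded holomorphic map
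whose components are the coordinates of $w$ and the coefficients of the
polynomials
$$P_i(\lambda;w)=\prod_j\big(\lambda-(G_j(w))_i\big),\qquad1\le i\le n.$$
Put $\Phi_s(w)=\Phi(w+sr'(w)\nu'(w))$. We show that for some $s_0>0$,
uniformly in $|s|\le s_0$,
\begin{equation}\label{lio}
S(x):=\Phi(F(x+sr\nu))-\Phi_s(F(x))\equiv0.
\end{equation}

Let $W=\nu'(F(x))$. Fix $\sigma_0>0$ so small that $|2Wr'-1|\le1/2$ on the
disc $\sigma\mapsto F(x+\sigma r\nu)$, $|\sigma|\le2\sigma_0$, for all $x$
near $\partial D$. Put $s_0=\sigma_0/8$. By Lemma \ref{form}(i) and the
Cauchy transform, there is a holomorphic function $b$ on $\sigma_0\DD$
with $b\equiv e^{\Theta'}/(2Wr')$ along that disc. Put
$$g(\sigma)=F(x+\sigma r\nu)-\sigma r'(x)b(\sigma)W.$$
Since $h_x(\sigma)\equiv1+\Re\sigma$, we have
$r'(g(\sigma))/r'(x)\equiv e^{\Theta'}$. So $g$ is a disc in $D'$ through
$F(x)$, and
\begin{equation}\label{flat}
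g^*d\log r'\equiv g^*\theta',\qquad
S(x)\equiv\Phi_s(g(s))-\Phi_s(g(0)).
\end{equation}
The second relation uses (\ref{tan}).

For any disc $f$ in $D$, the vector $Y=\partial_{\bar\tau}((r\nu)\circ f)$
satisfies $|Y|\la r$ and
$$Yr=\tfrac r2\,f^*(d\log r-\theta)(\partial_{\bar\tau}).$$
The same holds in $D'$. So, by (\ref{flat}), (\ref{reg}) and (\ref{tan}),
the map $\Phi_s\circ g$ is almost holomorphic, and $S$ is almost
holomorphic on the admissible discs over $g$.

Suppose that (\ref{lio}) fails. Then $|S|\ge r^{o(1)}$ along a sequence of
points $x^*$, where $s$ may vary with $x^*$. For small fixed
$\eps,\kappa>0$ consider
$$\mathcal L=\log\big(|S|^2+r(x^*)^\kappa\big)+|\Phi_s\circ F|^2+|F|^2
-\eps\sqrt{1+(L'-L'(x^*))^2}$$
on a collar of $\partial D$. Since $S$ is bounded, $\mathcal L$ attains
its maximum at some point $x$. Comparison with $\mathcal L(x^*)$ gives
$L'(x)/L'(x^*)\to1$ and $|S(x)|\ge r^{o(1)}$. At the cost of a negligible
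error, we may take $x$ generic.

Apply Lemma \ref{bm} to $\zeta\mapsto g(\sigma_0\zeta)$, and consider the
mean increment of each term of $\mathcal L$. Up to negligible errors:

$\bullet$ that of the first term is nonnegative, if $\kappa$ is small;

$\bullet$ that of the second is at least $c|S(x)|^2$, by (\ref{flat}) and
the Cauchy estimates;

$\bullet$ that of the last two together is nonnegative if $\eps$ is small,
since by (\ref{flat}) the Laplacian of the last term along $g$ is
$O(\eps|g'|^2)$.

By maximality, $S(x)$ is negligible. This contradiction proves
(\ref{lio}).
\smallskip

\textit{Step 6.} The first $n$ components of (\ref{lio}) show that
$|F(x+sr\nu)-F(x)|\le Cr^c$. Hence the normal derivative of $F$ is
$O(r^{c-1})$. The complex tangential derivatives are $O(r^{-1/2})$, so $F$
is H\"older on $\overline D$. Along the real normals we now have
$$\frac{\partial\log r'}{\partial\log r}=\partial_1h_x(0)+O(r|dF|)
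=1+O(r^c).$$
Therefore $r'\asymp r$.

Finally, the $i$-th coordinate of $x+sr\nu$ is a root of
$P_i(\cdot\,;F(x+sr\nu))$. By (\ref{lio}), every root of $P_i(\cdot\,;w)$
is within $Cr'^{\,c}$ of a root of $P_i(\cdot\,;w+sr'\nu')$. Using real
$s$ of both signs, we see that the set of roots moves by $O(r'^{\,c})$
along a normal segment of length $s_0r'/2$. This set has at most $k$
points, so each root moves by $O(r'^{\,c})$. Summing a geometric series,
we find that $\Phi$ extends continuously to $\overline{D'}$. Hence every
set $K_q=F^{-1}(q)$ is finite.\qed
\smallskip

{\it Proof of Proposition \ref{smo}.} Let $\gamma\in(0,1]$ be a H\"older
exponent of $F$. We first show that $JF^\alpha\in C^\infty(\overline D)$
for every multi-index $\alpha$.

We use Bell's identity. Let $\mathbf g$ be holomorphic, and let $\psi$ be
supported in a boundary patch on which $Zr\neq0$. Repeated integration by
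parts gives
\begin{equation}\label{bell}
\int\langle\psi,\mathbf g\rangle=\frac{(-1)^l}{l!}\int r^l
\Big\langle\Big(Z\circ\frac1{Zr}\Big)^l\psi,\mathbf g\Big\rangle,
\end{equation}
provided that $\mathbf g$ and $r^jZ^j\psi$, $j\le l$, belong to $L^2$.

For $t\ge1$ consider the $\ell^2$-valued holomorphic maps
$$E(w)=\big(t^{|\alpha|/2}w^\alpha/\sqrt{\alpha!}\,\big)_\alpha,\qquad
\ff=J\cdot E\circ F.$$
We claim that for $\chi\in C_0^\infty(\CC^n)$ and unit vectors $Z$,
\begin{equation}\label{fock}
|Z^j(\chi(F)\ff)-\chi(F)Z^j\ff|\le C_{\chi,j}\,t^{-1/2}|Z^j\ff|.
\end{equation}
Fix $x$ and let $w=F(x)$. The functional
$\Lambda(h)=Z^j(J\cdot h\circ F)(x)$ on holomorphic functions depends only
on the $j$-jet of $h$ at $w$. Put
$$a_\beta=\Lambda\big(\xi\mapsto
e^{t\langle\xi-w,w\rangle}(\xi-w)^\beta\big).$$
Then $a_\beta=0$ for $|\beta|>j$. Expanding
$\langle E(\xi),E(\xi')\rangle=e^{t\langle\xi,\xi'\rangle}$ at $(w,w)$, we
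get
$$|Z^j\ff(x)|^2=e^{t|w|^2}\sum_\beta t^{|\beta|}|a_\beta|^2/\beta!.$$
Since $Z\bar F=0$, the square of the left side of (\ref{fock}) is given by
the same formula, with $a_\beta$ replaced by
$\sum_{\alpha\ne0}\partial^\alpha\chi(w)a_{\alpha+\beta}/\alpha!$. This
proves (\ref{fock}).

Fix $p>0$ and an integer $l>2p+3$. Let $\|\cdot\|_\delta$ be the
$L^2$-norm on $\{\delta<r<2\delta\}$. For $0<\eps<1$ put
$$\omega(\delta)=\delta^{p-l}+\eps\delta^{-l},\qquad
m=\sup_\delta\|\nabla^l\ff\|_\delta/\omega(\delta).$$
Since $\ff\in L^2(D)$, the number $m$ is finite. We shall bound it
independently of $\eps$, for a suitable $t$. We may assume that $m$
exceeds any given constant depending on $t$. Then integration along the
normals gives
\begin{equation}\label{lot}
\|\nabla^j\ff\|_\delta\le C\delta m\,\omega(\delta),\qquad j<l.
\end{equation}
Here and below, constants without subscripts do not depend on $t$, $\eps$
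or the number $\eta$ introduced next.

Let $\eta>0$ be small. Since the fibers are finite, we can cover
$\partial D'$ by equal small balls with the following properties. The
doubled balls have overlap bounded in terms of $n$. The preimage of each
of them splits into disjoint relatively open pieces $P$, and each piece
has a unit vector $Z$ with $|2Zr-1|\le\eta$ on it. Take a partition of
unity near $\partial D'$ subordinate to the original balls. For each $P$,
let $\chi$ be the corresponding member of it.

Write $\tau_a\varphi=\varphi(\cdot+aZ)$. For small $\delta$ and
$0\le a\le\delta/2$ put
$$\Psi_P(a)=\int_Pr^l\chi(F)\,
\langle\tau_aZ^l\ff,\tau_{\delta-a}Z^l\ff\rangle.$$
By the mean value inequality in the direction $Z$ and the bounded overlap,
$$\sum_P\int_{P\cap\{\rho<r<2\rho\}}|\tau_a\nabla^l\ff|^2\le
Cm^2\frac\rho{\rho+a}\,\omega(\rho+a)^2.$$
Put $M=\delta^l\omega(\delta)^2\ge1$. Summation over dyadic $\rho$ gives
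\begin{equation}\label{sum}
\begin{gathered}
\sum_P\int_Pr^l|\nabla^l\ff|\,|\tau_\delta\nabla^l\ff|\le Cm^2M,\\
\sum_P\int_Pr^{l-1}|\tau_a\nabla^l\ff|\,|\tau_{\delta-a}\nabla^l\ff|
\le\frac{Cm^2M}{\sqrt{a\delta}}.
\end{gathered}
\end{equation}
An extra factor $r^\gamma$ in these integrals gains a factor
$\delta^\gamma$.

Let $\mathbf g=\tau_\delta Z^l\ff$ on $P$, and $\mathbf g=0$ on the other
pieces over the same ball. The trace
$F_*\mathbf g=\sum_j\det G_j'\cdot\mathbf g\circ G_j$ is square
integrable, hence holomorphic, on the part of $D'$ in that ball. By
(\ref{hopf}) it is $O(r'^{\,-N})$ near the support of $\chi$, uniformly in
$\delta$. So (\ref{bell}), applied in $D'$ with a large exponent, gives
$$\Big|\int_P\langle\chi(F)\ff,\mathbf g\rangle\Big|=
\Big|\int_{D'}\langle\chi E,F_*\mathbf g\rangle\Big|\le C_{\eta,t}.$$

Now apply (\ref{bell}) to the same integral in $D$. We have
$(2Zr)^{-l}=1+O(\eta)$. Using (\ref{fock}), (\ref{lot}) and (\ref{sum}),
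we obtain
$$\sum_P|\Psi_P(0)|\le
\big(C\eta+C_\eta t^{-1/2}+C_\eta\delta^\gamma\big)m^2M+C_{\eta,t}.$$

Differentiation in $a$ and integration by parts give
$$\Psi_P'(a)=-\int_P(Z-\bar Z)\big(r^l\chi(F)\big)\,
\langle\tau_aZ^l\ff,\tau_{\delta-a}Z^l\ff\rangle.$$
Here $|(Z-\bar Z)r|\le\eta$ and $|\nabla\chi(F)|\le C_\eta r^{\gamma-1}$.
By (\ref{sum}), the same bound as above holds for
$$\sum_P\Psi_P(\delta/2)=
\sum_P\int_Pr^l\chi(F)\,|\tau_{\delta/2}Z^l\ff|^2.$$

On $P$ we have $|\nabla^l\ff|\le C|Z^l\ff|+C|\nabla_T\nabla^{l-1}\ff|$,
where $\nabla_T$ is the complex tangential gradient. The Cauchy estimates
on tangential discs of radius $c\sqrt\delta$ and (\ref{lot}) give
$\|\nabla_T\nabla^{l-1}\ff\|_\delta\le C\sqrt\delta\,m\,\omega(\delta)$.
Also, translation by $\delta Z/2$ changes $\chi(F)$ by at most
$C_\eta\delta^\gamma$. Altogether,
$$\frac{\|\nabla^l\ff\|_\delta^2}{\omega(\delta)^2}\le
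\big(C\eta+C_\eta t^{-1/2}+C_\eta\delta^\gamma\big)m^2+C_{\eta,t}.$$

Choose $\eta$ small, then $t$ large, and then $\delta_0$ so small that the
coefficient of $m^2$ is at most $1/2$ for $\delta\le\delta_0$. For
$\delta>\delta_0$ the left side is bounded independently of $\eps$. Hence
$m$ is bounded independently of $\eps$, and
$\|\nabla^l\ff\|_\delta\le C_p\delta^{p-l}$. Since $p$ is arbitrary, all
functions $JF^\alpha$ are smooth on $\overline D$.

By (\ref{open}), $\int_{\mathbb B(x,r/2)}|J|^2\ge r^C$. So $J$ vanishes to
at most finite order at every boundary point. The division theorem gives
$F\in C^\infty(\overline D)$.\qed
\smallskip

{\it Proof of Theorem \ref{main}.} Combine Propositions \ref{hol} and
\ref{smo}.\qed
\smallskip

{\it Proof of Corollary \ref{cor}.} Cases (i) and (iii) are immediate. In
case (ii) we show that every $K_q$ is finite.

Let $B'$ be the Bergman kernel of $D'$. The function $B'(\cdot,\xi)$ is
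the projection of a bump function supported in a ball of radius
$r'(\xi)/2$. So Condition R gives
$|\partial_w^\alpha B'(w,\xi)|\le C_\alpha r'(\xi)^{-N_\alpha}$. For a
polynomial $h$ we have
$$\partial^\alpha F_*h(w)=
\int_Dh\,\overline J\,\partial_w^\alpha B'(w,F(\cdot)).$$
By (\ref{hopf}) and (\ref{bell}), with a partition of unity, this is
bounded uniformly in $w$. Thus $F_*h\in C^\infty(\overline{D'})$.

For a linear function $\ell$ put $\ell_j=\ell\circ G_j$ and
$$u=\prod_j\det G_j'\cdot\prod_{i<j}(\ell_i-\ell_j)^2.$$
Let $\sigma$ be a symmetric polynomial in $\ell_1,\dots,\ell_k$. Its
product with the Vandermonde determinant is a linear combination of
determinants $\det(\ell_j^{a_i})$. Hence $u\sigma$ is a linear combination
of determinants $\det\big(F_*\ell^{a_i+i'}\big)_{0\le i,i'<k}$. So
$u\sigma^N\in C^\infty(\overline{D'})$ for all $N\ge0$.

Choose points $w\to q$ with $r'(w)\asymp|w-q|$ and
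$|\mathcal J(w)|\ge r'^{\,C}$; this is possible by the density of generic
points. By the Cauchy estimates, $F$ is injective on a ball of radius
$r'^{\,C'}$ around each $G_j(w)$. So these $k$ points are at least
$r'^{\,C'}$ apart. Pass to a subsequence along which the directions of
their differences converge. Since also
$|\prod\det G_j'|=1/|\mathcal J|\ge r'^{\,C}$, the function $u$ vanishes
to at most finite order at $q$ for all $\ell$ outside finitely many
hyperplanes.

For such $\ell$ the division theorem shows that every $\sigma$ is
continuous at $q$. Hence $\ell(K_q)$ is finite. Taking $n$ independent
functions $\ell$, we see that $K_q$ is finite.\qed
\smallskip

{\it Proof of Corollary \ref{lip}.} Both domains are hyperconvex, hence
taut. By Theorem \ref{main}, $r'\circ F\asymp r$.

By \cite[Propositions 5 and 7]{NPT}, the property in (i) is equivalent to
the existence of $u\in PSH(D)$ with $-Cr\le u<0$. (For the necessity take
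$u=\exp g_D(z_0,\cdot)-1$.) This condition passes from $D'$ to $D$ by
composition with $F$, and from $D$ to $D'$ by taking $\max_ju\circ G_j$.

By \cite[Corollary 2]{NPT}, the property in (ii) is equivalent to
$1-l_D(z,w)\le C_Kr(w)$ for $z\in K$, $w\in D$. This passes from $D'$ to
$D$, because $l_D(z,w)\ge l_{D'}(F(z),F(w))$.\qed

\begin{thebibliography}{99}

\bibitem{Bar} D. E. Barrett, {\it Behavior of the Bergman projection on
the Diederich--Forn\ae ss worm}, Acta Math. 168 (1992), 1--10.

\bibitem{Bed} E. Bedford, {\it Proper holomorphic mappings}, Bull. Amer.
Math. Soc. 10 (1984), 157--175.

\bibitem{Bel1} S. Bell, {\it Biholomorphic mappings and the
$\bar\partial$-problem}, Ann. of Math. 114 (1981), 103--113.

\bibitem{Bel2} S. Bell, {\it Proper holomorphic mappings and the Bergman
projection}, Duke Math. J. 48 (1981), 167--175.

\bibitem{BC} S. Bell, D. Catlin, {\it Boundary regularity of proper
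holomorphic mappings}, Duke Math. J. 49 (1982), 385--396.

\bibitem{BL} S. Bell, E. Ligocka, {\it A simplification and extension of
Fefferman's theorem on biholomorphic mappings}, Invent. Math. 57 (1980),
283--289.

\bibitem{BS1} H. P. Boas, E. J. Straube, {\it Sobolev estimates for the
$\bar\partial$-Neumann operator on domains in $\CC^n$ admitting a defining
function that is plurisubharmonic on the boundary}, Math. Z. 206 (1991),
81--88.

\bibitem{BS2} H. P. Boas, E. J. Straube, {\it De Rham cohomology of
manifolds containing the points of infinite type, and Sobolev estimates
for the $\bar\partial$-Neumann problem}, J. Geom. Anal. 3 (1993),
225--235.

\bibitem{Cat} D. Catlin, {\it Global regularity of the
$\bar\partial$-Neumann problem}, Proc. Sympos. Pure Math. 41 (1984),
39--49.

\bibitem{Chr} M. Christ, {\it Global $C^\infty$ irregularity of the
$\bar\partial$-Neumann problem for worm domains}, J. Amer. Math. Soc. 9
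(1996), 1171--1185.

\bibitem{DF1} K. Diederich, J. E. Forn\ae ss, {\it Pseudoconvex domains:
bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. 39
(1977), 129--141.

\bibitem{DF2} K. Diederich, J. E. Forn\ae ss, {\it Boundary regularity of
proper holomorphic mappings}, Invent. Math. 67 (1982), 363--384.

\bibitem{Fef} C. Fefferman, {\it The Bergman kernel and biholomorphic
mappings of pseudoconvex domains}, Invent. Math. 26 (1974), 1--65.

\bibitem{Koh} J. J. Kohn, {\it Global regularity for $\bar\partial$ on
weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. 181 (1973),
273--292.

\bibitem{Kra} S. G. Krantz, {\it Smoothness to the boundary of
biholomorphic mappings}, arXiv:1208.5751.

\bibitem{Lem} L. Lempert, {\it La m\'etrique de Kobayashi et la
repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France 109
(1981), 427--474.

\bibitem{McN} J. D. McNeal, {\it Non-holomorphic projections and extension
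of biholomorphic mappings}, arXiv:1205.0284.

\bibitem{NPT} N. Nikolov, P. Pflug, P. J. Thomas, {\it Lipschitzness of
the Lempert and Green functions}, Proc. Amer. Math. Soc. 137 (2009),
2027--2036.

\bibitem{PZ} P. Pflug, W. Zwonek, {\it Boundary behavior of the
Kobayashi--Royden metric in smooth pseudoconvex domains}, arXiv:0909.5604.

\bibitem{Sib} N. Sibony, {\it Une classe de domaines pseudoconvexes}, Duke
Math. J. 55 (1987), 299--319.

\end{thebibliography}

\end{document}
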